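\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\sK}{\mathsf K}
\newcommand{\sR}{\mathsf R}
\newcommand{\sV}{\mathsf V}
\newcommand{\gen}{\mathsf g}
\newcommand{\ep}{\epsilon}

\title[Fisher zeros via the Dirac spectrum]{Fisher zeros of Ising models on surfaces\\ via the Dirac spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The formula of Livine and Bonzom, proved by Lis, turns polyhedra into complex zeros of Ising partition functions with specially tuned couplings. We determine instead \emph{all} zeros of a \emph{given} model in its critical window. The model lives on fine, possibly irregular triangulations of a closed Riemannian surface of any genus, with cone points allowed.

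We show that at complex and inhomogeneous near-critical couplings the partition function converges, after removal of a Gaussian factor, to a signed sum of regularised Pfaffians of massive Dirac operators. For planar graphs it follows that the rescaled Fisher zeros converge to Dirac eigenvalues, and that their distance from the critical point obeys Willmore's bound $4\pi$. We also prove a Weyl law on all mesoscopic scales for smooth metrics, and an exact and sharp Willmore inequality for the Livine--Bonzom zeros.
\end{abstract}

\maketitle

\section{Introduction and main results}

Lee and Yang~\cite{LY} proposed to read phase transitions off the complex zeros of the partition function, and Fisher~\cite{Fis} applied this idea to the temperature variable. According to finite-size scaling~\cite{IPZ}, the first Fisher zeros of a two dimensional Ising model of size $1/\delta$ lie at distance of order $\delta$ from the critical point, at universal rescaled positions. This can be checked for periodic lattices on flat tori and cylinders, where Fourier analysis gives product formulas~\cite{FF,BK}. On curved closed surfaces the model has been studied numerically~\cite{HL,CSM,BO} and by field theory~\cite{GV}. The closest rigorous results known to us concern near-critical correlations in planar domains~\cite{Park,CIM}, and massless Laplace and Kasteleyn determinants on flat surfaces with cones~\cite{IK,Bas}. They do not locate zeros.

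A different source of zeros was found by Livine and Bonzom~\cite{LB} and established by Lis~\cite{Lis}: every polyhedral sphere in $\mathbb R^3$ yields one. Here the couplings are dictated by the polyhedron, so the formula does not say where the zeros in temperature of a given model are. In positive genus it applies only to signed versions of the partition function. In this article we solve both problems in the critical window.

We begin with the setting. Let $M$ be a closed connected oriented surface of genus $\gen$. It carries a metric $g$ which is smooth outside a finite set $\cC$, and is a Euclidean cone of arbitrary angle near each point of $\cC$. For $\delta\to0$ along a sequence, let $G=G_\delta=(V,E)$ be geodesic triangulations of $M$ with $\cC\subset V$. We assume that the edge lengths $\ell_e$ and the diameters of the faces are uniformly comparable to $\delta$, and that the angles are uniformly bounded below. We write $U$ for the vertex set of the dual graph $G^*$, and identify the edges of $G^*$ with $E$.

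The face $T_u$, $u\in U$, has a \emph{model triangle}, the Euclidean triangle with the same side lengths. Let $s_u$ be its semiperimeter, $\varphi_{ue}$ its angle opposite to $e$, and $r_u=\Area(T_u)/s_u$. For $e=\{u,u'\}$ put
\begin{equation}\label{eq:y}
y_e=\sqrt{\tan\frac{\varphi_{ue}}2\,\tan\frac{\varphi_{u'e}}2}.
\end{equation}
These are the moduli of the Livine--Bonzom weights, and in the plane they are the critical weights of~\cite{LisCP}. Up to a nonvanishing factor, the Ising partition function on $G^*$ with couplings $\tanh J_e=x_e$ is $Z(x)=\sum_\omega\prod_{e\in\omega}x_e$, the sum being over even subgraphs. A spin structure $\ep$ on $M$ defines a quadratic form $q_\ep$ on $H_1(M,\mathbb Z_2)$, and (see~\cite{Cim})
\begin{equation}\label{eq:arf}
Z=2^{-\gen}\sum_\ep(-1)^{\operatorname{Arf}(\ep)}Z_\ep,\qquad\text{where}\quad Z_\ep(x)=\sum_\omega(-1)^{q_\ep(\omega)}\prod_{e\in\omega}x_e .
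\end{equation}

We consider near-critical weights $x_e=y_e(1-\delta a_e)$ with $a_e\in\mathbb C$. We say that $a=a(\delta)$ \emph{has mass} $m\in L^\infty(M,\mathbb C)$ if it is uniformly bounded and
\[
\delta\sum_{e\in E}\ell_e\,a_e\,f(p_e)\longrightarrow\int_M fm
\]
for all continuous $f$, where $p_e$ is the midpoint of $e$. Every bounded sequence has a mass along a subsequence. For example, $b_e=(r_u+r_{u'})/(2\delta)$ has mass $1$. We will see that $Z_\ep>0$ at $a=b$. Let $Q_\delta(a)$ be the second order Taylor polynomial at $a=b$ of $4^{-\gen}\sum_\ep\log Z_\ep(y(1-\delta a))$.

Let $D_\ep$ be the Dirac operator of $(M,g,\ep)$, normalised to be skew-adjoint (Section~\ref{s:dirac}). Recall the regularised determinant ${\det}_3(1+K)=\prod_j(1+\kappa_j)e^{-\kappa_j+\kappa_j^2/2}$, where $\kappa_j$ are the eigenvalues of an operator $K$ in the Schatten class $S_3$. The function
\[
\Delta_\ep(m)={\det}_3\big(1+(m-1)(D_\ep+1)^{-1}\big)
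\]
vanishes exactly when $D_\ep+m$ has a kernel. We call a function on $L^\infty$ entire, or polynomial, if it is so on every finite dimensional subspace.

\begin{theorem}[Scaling limit]\label{thm:main}
There is a unique family of entire functions $\cP_\ep$ on $L^\infty(M,\mathbb C)$ with $\cP_\ep(1)>0$ such that
\begin{itemize}
\item[(i)] $\cP_\ep^2=e^{h_\ep}\Delta_\ep$ for some polynomials $h_\ep$ of degree at most two with $\sum_\ep h_\ep=0$;
\item[(ii)] $\cP_\ep(m+t)/\cP_{\ep'}(m+t)\to1$ as $t\to+\infty$, for all $m,\ep,\ep'$.
\end{itemize}
If $a$ has mass $m$, then $e^{-Q_\delta(a)}Z_\ep(y(1-\delta a))\to\cP_\ep(m)$. Consequently
\[
e^{-Q_\delta(a)}\,Z\big(y(1-\delta a)\big)\longrightarrow\cZ(m):=2^{-\gen}\sum_\ep(-1)^{\operatorname{Arf}(\ep)}\cP_\ep(m).
\]
\end{theorem}

The limit does not depend on the triangulations. In the planar case $\gen=0$ it is simply the square root of $\Delta$.

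To speak of zeros in temperature, assume that $y_e\le1$, which is the Delaunay condition. Define $J_e\in(0,\infty]$ by $\tanh J_e=y_e$, and let $Z_\delta(\beta)=Z((\tanh\beta J_e)_e)$. Passing to a subsequence if necessary, assume that $(2J_e/\sinh 2J_e)_e$ has a mass $\rho$. This function is bounded away from zero. Indeed, $\varphi_{ue}+\varphi_{u'e}$ has local average $2\pi/3$, so a positive proportion of the edges in any disc have $y_e$ bounded away from one.

\begin{theorem}[Fisher zeros]\label{thm:zeros}
The zeros of $\lambda\mapsto Z_\delta(1-\delta\lambda)$ converge locally in $\mathbb C$, with multiplicities, to the zeros of the nonzero entire function $\lambda\mapsto\cZ(\lambda\rho)$.

If $\gen=0$, then the eigenvalues of $\rho^{-1}D$ can be listed as $\pm i\mu_1,\pm i\mu_2,\dots$, each taken twice, and the zeros of $Z_\delta$ at distance $O(\delta)$ from the critical point are exactly
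\[
\beta=1\pm i\delta\mu_k+o(\delta),\qquad k=1,2,\dots
\]
Moreover, if $\gen=0$, then every zero $m$ of $\cZ$ satisfies $\int_M|m|^2\ge4\pi$. In particular $\mu_k^2\int_M\rho^2\ge4\pi$. The constant is attained by $m=i$ on the unit round sphere.
\end{theorem}

The next result reaches beyond the critical window. It confines the zeros to a cusp around the imaginary axis, and shows that their density vanishes linearly at the critical point, as on the square lattice, with a universal slope. We use the weights
\[
x_e(\lambda)=y_e\,(1+\lambda r_u)^{-1/2}(1+\lambda r_{u'})^{-1/2},
\]
which correspond to the constant mass $\lambda$. Note that $Z_\ep(x(\lambda))$ is a rational function of $\lambda$.

\begin{theorem}[Weyl law]\label{thm:weyl}
Let $\cC=\emptyset$. There is a constant $C$ such that for small $\delta$ all zeros of $Z_\ep(x(\lambda))$ satisfy $-C\delta(1+|\lambda|^2)\le\Re\lambda\le0$. If $t\to\infty$ and $\delta t\to0$, then the number of zeros with $|\lambda|\le t$ is $(1+o(1))\Area(M)\,t^2/(4\pi)$.
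\end{theorem}

Finally, for the Livine--Bonzom zeros the bound $4\pi$ has an exact lattice form, which involves nothing but the weights. Let $x^*=(1-x)/(1+x)$ be the Kramers--Wannier dual of $x$, and
\[
W(x)=4\arctan|x|+4\arctan|x^*|-\pi .
\]
In terms of the round distance $\mathrm d$ on the Riemann sphere, $W(x)=2(\mathrm d(0,x)+\mathrm d(x,1)-\mathrm d(0,1))$. Hence $W\ge0$, it vanishes exactly on the ferromagnetic interval $[0,1]$, and near an interior point of this interval it is of order $(\operatorname{Im}x)^2$.

\begin{theorem}[Exact Willmore inequality]\label{thm:willmore}
Consider a triangulation of the sphere immersed in $\mathbb R^3$ with nondegenerate flat faces and exterior dihedral angles $\vartheta_e\in[-\pi,\pi]$. Let $x_e=y_ee^{i\vartheta_e/2}$ be the corresponding zero of $Z$ from~\cite{LB,Lis}. Then $\sum_eW(x_e)\ge2\pi$, with equality for the regular tetrahedron.
\end{theorem}

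The proof of Theorem~\ref{thm:main} starts from the fact that the Kac--Ward determinant with weights~\eqref{eq:y} is the determinant of the upwind finite volume scheme for $D_\ep$. The Wilson fermion form of the Ising model behind this identity is known in physics~\cite{BBPP,BO}, and the energy identity of the scheme is standard in numerical analysis~\cite{VV}. The scheme is not consistent pointwise on irregular triangulations. We show that its dissipation nevertheless yields a uniform elliptic estimate in the conformally invariant space $H^{1/2}$, cone points included. This gives convergence of each determinant up to a Gaussian factor. These factors are then matched by twisting with flat line bundles, a device used for dimers in~\cite{Dub,Bas}. Theorem~\ref{thm:willmore} is deduced from an inequality of Bobenko~\cite{Bob}.

\begin{remark}
Divide each face of the unit cube into $N^2$ squares, and cut each square by a diagonal. The diagonals have $y_e=1$, so we obtain the homogeneous square lattice model with $n=6N^2$ spins. By Theorem~\ref{thm:zeros} its zeros in the coupling constant are $J_c\pm i\mu_k/(4N)+o(1/N)$, where $\pm i\mu_k$ are now the Dirac eigenvalues of the cube. They satisfy $|J-J_c|\ge(1-o(1))\sqrt{\pi/(4n)}$, and the same holds for any sphere glued from squares.
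\end{remark}

\begin{remark}
Let $\gen=0$, let $g$ be smooth, and let $m=iH$ with $H$ smooth and real. A null vector $\psi$ of $D+m$ represents a branched conformal immersion of $M$ in $\mathbb R^3$ with metric $|\psi|^4g$ and mean curvature $\pm H/|\psi|^2$, see~\cite{Fri}. Its Willmore energy is $\int H^2$. So for smooth $\rho$, \emph{every} limiting zero in temperature comes from a surface in $\mathbb R^3$, by the continuum version of the Livine--Bonzom mechanism.
\end{remark}

\begin{remark}
We conjecture that $\sum_eW(x_e)\ge2\pi$ for every zero of $Z$ on every planar graph. We have not been able to prove this. Besides Theorem~\ref{thm:willmore}, the evidence is that on spheres glued from squares it predicts precisely the constant $\sqrt{\pi/4}$ above.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

Throughout, $\delta$ is small and constants do not depend on it. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2(M,g)$, and $\|\cdot\|_{S_p}$ for Schatten norms. The spin structure $\ep$ is fixed and mostly omitted.

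\subsection{The Dirac operator}\label{s:dirac}
A spin structure is a complex line bundle $S$ with $S^{\otimes2}=TM$. Spinors are sections of the rank two bundle $S\otimes_{\mathbb R}\mathbb C$. For a unit tangent vector $n$, let $\gamma(n)$ be the reflection of $S$ that fixes the square roots of $n$, and let $P(n)=(1+\gamma(n))/2$ be the projection onto their span. The map $\gamma$ extends linearly to all vectors, and to one-forms by duality. In an orthonormal frame, $D=\gamma(e_1)\nabla_{e_1}+\gamma(e_2)\nabla_{e_2}$.

To specify the domain at the cone points, write $g=e^{2\sigma}g_0$ with $g_0$ smooth, and flat near $\cC$. Then $e^\sigma\in L^p(g_0)$ for some $p\in(2,3)$, and $D=e^{-3\sigma/2}D_0e^{\sigma/2}$, where $D_0$ is the Dirac operator of $g_0$. Let $\cH$ be the space of spinors $\phi$ for which
\[
\|\phi\|_\cH:=\|e^{\sigma/2}\phi\|_{H^{1/2}(g_0)}<\infty .
\]
By the Sobolev embedding, $\cH\subset L^4(M,g)$. Since points have zero $H^{1/2}$-capacity, $C_c^\infty(M\setminus\cC)$ is dense in $\cH$. The inclusion $\iota:\cH\to L^2$ is unitarily equivalent to multiplication by $e^{\sigma/2}$ from $H^{1/2}(g_0)$ to $L^2(g_0)$. It therefore belongs to $S_{2p}$, by the Kato--Seiler--Simon inequality $\|f(x)h(i\nabla)\|_{S_q}\le C\|f\|_{L^q}\|h\|_{L^q}$, $q\ge2$, applied in charts~\cite[Theorem~4.1]{Sim}.

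The operator $D+1:\cH\to\cH^*$ is a compact perturbation of a Fredholm operator of index zero, and $\Re\langle(D+1)\phi,\phi\rangle=\|\phi\|^2$. Hence it is an isomorphism, and so is $D-1$. Thus $D$ is skew-adjoint on $\{\phi\in\cH:D\phi\in L^2\}$, and $R=(D+1)^{-1}$ belongs to $S_p$.

\subsection{The Kac--Ward determinant and a discrete Dirac operator}
We trivialise tangent vectors and spinors over $T_u$ by radial parallel transport from an interior point $p_u$. In these frames the connection coefficients are $O(\delta)$. The model triangle can be placed so that its outer unit normals $n_{ue}$ agree with those of $T_u$ up to $O(\delta^2)$. The transition map across an edge is then within $O(\delta^2)$ of one of the two spinor lifts of the rotation that glues the model triangles. Near $\cC$ all these errors vanish.

Let $X\subset L^2$ be the space of spinors $\xi$ that have a constant value $\xi_u$ on each $T_u$, and let $\Pi$ be the orthogonal projection onto $X$. Values on adjacent faces are always compared by means of the lift just described. For weights $z$ on the directed edges of $G^*$, define operators on $X$ by
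\[
(\sK_z\xi)_u=\frac1{s_u}\sum_{e=\{u,u'\}}\ell_e\,z_{u'u}\,P(-n_{ue})\,\xi_{u'},\qquad \sD_z=r^{-1}(1-\sK_z),\qquad \sD=\sD_1 .
\]
Put $\mathcal J(\xi)^2=\sum_e\ell_e|\xi_u-\xi_{u'}|^2$.

\begin{lemma}\label{lem:KW}
If $z_{uu'}=z_{u'u}=z_e$, then $\det(1-\sK_z)=Z_\ep(yz)^2$. If $0\le z_e<1$ for all $e$, then $Z_\ep(yz)>0$. Moreover, for $\xi,\zeta\in X$,
\begin{equation}\label{eq:flux}
\langle\sD\xi,\zeta\rangle=\sum_{e=\{u,u'\}}\ell_e\Big\langle\gamma(n_{ue})\frac{\xi_u+\xi_{u'}}2+\frac{\xi_u-\xi_{u'}}2,\ \zeta_u-\zeta_{u'}\Big\rangle,\qquad
\Re\langle\sD\xi,\xi\rangle=\tfrac12\mathcal J(\xi)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By the Kac--Ward formula on surfaces~\cite[Theorem~2.1 and Section~3.1]{Cim}, $Z_\ep(x)^2=\det(1-\Lambda)$, where $\tr\Lambda^k$ is the sum of $\pm\prod x_e$ over rooted closed non-backtracking walks of length $k$. The sign is the one acquired by a square root of the tangent vector followed continuously around the walk.

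The trace of $\sK_z^k$ is also a sum over closed walks. It involves the product of the projections $P(\nu)$, where $\nu$ runs through the unit normals along which the walk crosses the edges of $G$. Backtracking walks do not contribute, as $P(\nu)P(-\nu)=0$. If the walk enters $T_u$ through $e_1$ and leaves through $e_2$, then $\nu$ turns by $\pm\varphi_{ue_3}$. So the trace of the product is the above sign times the product of the factors $\cos(\varphi_{ue_3}/2)$. The half-angle formulas give
\[
\frac{\sqrt{\ell_{e_1}\ell_{e_2}}}{s_u}\cos\frac{\varphi_{ue_3}}2=\sqrt{\frac{s_u-\ell_{e_3}}{s_u}}=\sqrt{\tan\frac{\varphi_{ue_1}}2\tan\frac{\varphi_{ue_2}}2}.
\]
Hence $\tr\sK_z^k=\tr\Lambda^k$ for all $k\ge1$, which proves the first claim.

Since $\sum_e\ell_en_{ue}=0$, we have $\sum_e\ell_eP(\pm n_{ue})=s_u$. By Cauchy--Schwarz, $\sK_z$ has norm at most $\max|z|$ with respect to $\sum_us_u|\xi_u|^2$. (This is the contraction property from~\cite{LisCP,Lis}.) Positivity of $Z_\ep$ follows by continuity from $z=0$. The same relation gives
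\[
\Area(T_u)\,(\sD\xi)_u=\sum_e\ell_e\big(P(n_{ue})\xi_u-P(-n_{ue})\xi_{u'}\big),
\]
and grouping by edges yields the first identity in~\eqref{eq:flux}. For $\zeta=\xi$, the terms containing $\gamma$ have total real part $\frac12\sum_u\langle\gamma(\sum_e\ell_en_{ue})\xi_u,\xi_u\rangle=0$.
\end{proof}

\subsection{Comparison with the continuum}
For $\phi\in\cH$ let
\[
\omega(\phi)^2=\delta^{-1}\|\phi-\Pi\phi\|^2+\mathcal J(\Pi\phi)^2 .
\]

\begin{lemma}\label{lem:omega}
We have $\omega(\phi)\le C\|\phi\|_\cH$. If $\phi\in H^1(M,g)$ vanishes near $\cC$, then $\omega(\phi)\le C\delta^{1/2}\|\phi\|_{H^1}$.
\end{lemma}

\begin{proof}
Let $N_e=T_u\cup T_{u'}$. Reading $\phi$ in our frames, we have
\[
\omega(\phi)^2\le C\sum_e\delta^{-3}\iint_{N_e\times N_e}|\phi(p)-\phi(p')|^2 .
\]
The second claim now follows from the Poincar\'e inequality.

For the first, let $\kappa=\min(1,\delta/\operatorname{dist}(\cdot,\cC))$, or $\kappa=\delta$ if $\cC=\emptyset$. If $N_e$ is within distance $\delta$ of $\cC$, its term is at most $C\delta^{-1}\int_{N_e}\kappa^2|\phi|^2$. On any other $N_e$, the function $\sigma$ oscillates by $O(\kappa)$, and our frames differ from a constant rotation of a smooth $g_0$-frame by $O(\kappa)$. The $g_0$-diameter of $N_e$ is comparable to $\delta e^{-\sigma}$. With $\tilde\phi=e^{\sigma/2}\phi$ read in the $g_0$-frame, the term of $e$ is thus at most
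\[
C\iint_{N_e\times N_e}\frac{|\tilde\phi(p)-\tilde\phi(p')|^2}{\operatorname{dist}_{g_0}(p,p')^3}\,dA_{g_0}dA_{g_0}+C\delta^{-1}\int_{N_e}\kappa^2|\phi|^2 .
\]
The double integrals are parts of the Gagliardo $H^{1/2}$ seminorm, and add up to at most $C\|\phi\|_\cH^2$. The remaining terms add up to at most $C\|\kappa^2/\delta\|\,\|\phi\|_{L^4}^2$, and $\|\kappa^2/\delta\|\le C$.
\end{proof}

We next smooth out elements of $X$. Let $(\chi_v)_{v\in V}$ be a smooth partition of unity subordinate to the open stars of the vertices, with $|\nabla\chi_v|\le C/\delta$. For $v\notin\cC$, let $\xi^v$ be obtained on the star of $v$ by radial parallel transport of the value of $\xi$ on one adjacent face. For $v\in\cC$ let $\xi^v=0$. Then $I\xi=\sum_v\chi_v\xi^v$ belongs to $C_c^\infty(M\setminus\cC)$.

Let $j_u$ be the sum of $\delta^2|\xi_u|$, of the moduli of the jumps of $\xi$ across all edges that touch $T_u$, and of $|\xi_u|$ if $T_u$ touches $\cC$. On $T_u$ we have $|I\xi-\xi|+\delta|\nabla I\xi|\le Cj_u$. With $\hat{\mathcal J}(\xi)^2=\delta\sum_uj_u^2$ this gives
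\begin{equation}\label{eq:I}
\|I\xi-\xi\|+\delta\|\nabla I\xi\|\le C\delta^{1/2}\hat{\mathcal J}(\xi).
\end{equation}

\begin{lemma}\label{lem:cons}
For $\xi\in X$ and $\phi\in\cH$,
\[
|\langle DI\xi-\sD\xi,\phi\rangle|\le C\hat{\mathcal J}(\xi)\,\omega(\phi)+C\delta\|\xi\|\,\|\phi\| .
\]
\end{lemma}

\begin{proof}
Let $\zeta=\Pi\phi$. The difference $\phi-\zeta$ is orthogonal to $\sD\xi$, and $|\langle DI\xi,\phi-\zeta\rangle|\le C\hat{\mathcal J}(\xi)\omega(\phi)$ by~\eqref{eq:I}. Integrating by parts on each face,
\[
\langle DI\xi,\zeta\rangle=\sum_{e=\{u,u'\}}\int_e\big\langle\gamma(n_{ue})I\xi,\ \zeta_u-\zeta_{u'}\big\rangle+O(\delta\|\xi\|\,\|\zeta\|).
\]
On $e$, the vector $\gamma(n_{ue})I\xi$ differs from the corresponding vector in~\eqref{eq:flux} by at most $Cj_u$. Cauchy--Schwarz bounds the resulting sum by $C\hat{\mathcal J}(\xi)\mathcal J(\zeta)$.
\end{proof}

\subsection{An elliptic estimate and convergence of resolvents}
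Consider the following norms on $L^2$, which are dual to each other:
\[
\|\xi\|_+^2=\inf_{\phi\in\cH}\big(\|\phi\|_\cH^2+\delta^{-1}\|\xi-\phi\|^2\big),\qquad \|f\|_-^2=\|f\|_{\cH^*}^2+\delta\|f\|^2 .
\]
We have $\|\xi\|\le C\|\xi\|_+$, and $\|\Pi\phi\|_+\le C\|\phi\|_\cH$ by Lemma~\ref{lem:omega}. By~\eqref{eq:flux} the operator $\sR=(\sD+1)^{-1}\Pi$ is well defined.

\begin{lemma}\label{lem:ell}
If $\xi=\sR f$, then $\|\xi\|_++\|I\xi\|_\cH+\hat{\mathcal J}(\xi)\le C\|f\|_-$.
\end{lemma}

\begin{proof}
For $\phi\in\cH$ we have $|\langle(\sD+1)\xi,\phi\rangle|=|\langle f,\Pi\phi\rangle|\le C\|f\|_-\|\phi\|_\cH$. Together with~\eqref{eq:I} and Lemmas~\ref{lem:omega} and~\ref{lem:cons}, this bounds $(D+1)I\xi$ in $\cH^*$. As $D+1$ is an isomorphism,
\begin{equation}\label{eq:step1}
\|\xi\|_++\|I\xi\|_\cH\le C\big(\|f\|_-+\hat{\mathcal J}(\xi)+\delta\|\xi\|\big).
\end{equation}

To compare $\hat{\mathcal J}$ with $\mathcal J$ we must control the faces at the cone points. Let $T_u$ touch $c\in\cC$, let $L$ be large, and let $B$ be the ball of radius $L\delta$ around $c$. Each face $T_w\subset B$ satisfies $\delta|\xi_u|^2\le2\delta|\xi_w|^2+C_L\mathcal J(\xi)^2$, and there are of order $L^2$ such faces. Since $\cH\subset L^4$, we have $\int_B|\xi|^2\le CL\delta\|\xi\|_+^2$. Averaging over $w$ gives
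\[
\delta|\xi_u|^2\le CL^{-1}\|\xi\|_+^2+C_L\mathcal J(\xi)^2 .
\]
Therefore $\hat{\mathcal J}(\xi)\le C_L\mathcal J(\xi)+C(L^{-1/2}+\delta)\|\xi\|_+$, with $C$ independent of $L$.

Finally,~\eqref{eq:flux} gives $\mathcal J(\xi)^2\le2\Re\langle f,\xi\rangle\le2\|f\|_-\|\xi\|_+$. For $L$ large and $\delta$ small,~\eqref{eq:step1} now becomes $\|\xi\|_+\le C\|f\|_-+C(\|f\|_-\|\xi\|_+)^{1/2}$, and all three bounds follow.
\end{proof}

\begin{lemma}\label{lem:res}
$\|\sR-R\|_{S_3}\to0$.
\end{lemma}

\begin{proof}
We have $\|\Pi f\|_-^2=\langle Bf,f\rangle$ with $B=\Pi(\iota\iota^*+\delta)\Pi$. Since $\sR=\Pi\sR\Pi$, Lemma~\ref{lem:ell} gives $|\langle\sR f,f'\rangle|\le C\|B^{1/2}f\|\,\|B^{1/2}f'\|$. Hence $\sR=B^{1/2}TB^{1/2}$ with $\|T\|\le C$. As $\dim X\le C\delta^{-2}$ and $p>2$,
\[
\|\sR\|_{S_p}\le C\|B\|_{S_p}\le C\big(\|\iota\|_{S_{2p}}^2+\delta^{1-2/p}\big)\le C .
\]
Because $p<3$, it remains to prove convergence in operator norm.

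Let $f_\delta\to f$ weakly along a subsequence, and $\xi=\sR f_\delta$. By Lemma~\ref{lem:ell}, along a further subsequence $I\xi$ converges to some $\psi$, weakly in $\cH$ and strongly in $L^2$. By~\eqref{eq:I} also $\xi\to\psi$ in $L^2$. For $\phi\in C_c^\infty(M\setminus\cC)$ we have $\omega(\phi)\to0$, so Lemma~\ref{lem:cons} yields $\langle(D+1)\psi,\phi\rangle=\langle f,\phi\rangle$. By density $\psi=Rf$. Since $R$ is compact, $Rf_\delta\to Rf$ as well. Thus $(\sR-R)f_\delta\to0$ for every bounded sequence $f_\delta$.
\end{proof}

\subsection{Twisted determinants}
Fix sequences $a^1=b,a^2,\dots,a^l$ with masses $m^1=1,m^2,\dots,m^l$. For $\lambda\in\mathbb C^l$ put $a^\lambda=\sum_j\lambda_ja^j$ and $m^\lambda=\sum_j\lambda_jm^j$, and let $\mathbf 1=(1,0,\dots,0)$. Fix smooth closed real one-forms that vanish near $\cC$ and represent a basis of $H^1(M,\mathbb Z)$. We use them to identify $A\in\mathbb C^{2\gen}$ with a one-form. Let
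\[
z_{u'u}=(1-\delta a^\lambda_e)\exp\Big(-i\int_{u'}^uA\Big),\qquad F_\delta(\lambda,A)=\det(1-\sK_z),
\]
where the integral runs from $p_{u'}$ through $p_e$ to $p_u$. The expansion in closed walks from Lemma~\ref{lem:KW} shows that for $k\in\mathbb Z^{2\gen}$,
\begin{equation}\label{eq:sym}
F_\delta(\lambda,A+2\pi k)=F_\delta(\lambda,-A)=F_\delta(\lambda,A),\qquad F_\delta(\lambda,\pi k)=Z_{\ep+k}\big(y(1-\delta a^\lambda)\big)^2 .
\end{equation}

\begin{lemma}\label{lem:det}
There are polynomials $L_\delta(\lambda,A)$ of degree at most two such that, locally uniformly,
\[
e^{-L_\delta}F_\delta\longrightarrow F(\lambda,A):={\det}_3\big(1+(m^\lambda+i\gamma(A)-1)R\big).
\]
Moreover, $L_\delta(\lambda,A)-L_\delta(\lambda,0)$ converges.
\end{lemma}

\begin{proof}
Let $\sV=(\sD_z-\sD)\Pi$. Locally uniformly in $(\lambda,A)$ we have $\sV=\sV_1+\sV_2+O(\delta^2)$ in operator norm, where $\sV_1=O(1)$ is linear and $\sV_2=O(\delta)$ is quadratic.

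We claim that $\sV\to m^\lambda+i\gamma(A)$ weakly. For $\phi,\phi'\in C_c^\infty(M\setminus\cC)$, add the two orientations of each edge, and use $P(n)+P(-n)=1$ and $P(n)-P(-n)=\gamma(n)$. This gives
\[
\langle\sV\phi,\phi'\rangle=\sum_{e=\{u,u'\}}\ell_e\Big\langle\Big(\delta a_e^\lambda+i\gamma(n_{ue})\int_u^{u'}A\Big)\phi,\ \phi'\Big\rangle(p_e)+O(\delta).
\]
The first part tends to $\langle m^\lambda\phi,\phi'\rangle$. In the second, split each integral at $p_e$ and group the terms by faces. In a Euclidean triangle $T$, the divergence theorem gives $\sum_e\ell_eA(p_e-p_u)\,n_{ue}=\Area(T)A$ for constant $A$. So the second part tends to $\langle i\gamma(A)\phi,\phi'\rangle$.

Up to a nonzero constant, $F_\delta$ equals
\[
\det(1+K)={\det}_3(1+K)\exp\big(\tr K-\tfrac12\tr K^2\big),\qquad K=(\sV-1)\sR .
\]
The function ${\det}_3(1+\cdot)$ is Lipschitz on bounded subsets of $S_3$~\cite[Theorem~9.2]{Sim}. By Lemma~\ref{lem:res} we may therefore replace both $\sR$ and $R$ in it by one fixed operator of finite rank, with an arbitrarily small error. It then becomes a continuous function of finitely many matrix elements of $\sV$. Hence ${\det}_3(1+K)\to F$, locally uniformly by Montel's theorem.

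By H\"older's inequality and $\dim X\le C\delta^{-2}$, we have $\|\sR\|_{S_1}\le C\delta^{-4/3}$ and $\|\sR\|_{S_2}^2\le C\delta^{-2/3}$. So up to $O(\delta^{1/3})$, the exponent above is the quadratic polynomial
\[
\tr\big((\sV_1+\sV_2-1)\sR\big)-\tfrac12\tr\big(((\sV_1-1)\sR)^2\big).
\]
This proves the first claim.

Let $\Theta$ be one of the maps $A\mapsto A+2\pi k$ and $A\mapsto-A$. Since $F(\mathbf 1,0)=1$, there is a closed ball on which neither $F$ nor $F\circ\Theta$ vanishes. By~\eqref{eq:sym}, $\exp(L_\delta\circ\Theta-L_\delta)$ converges on it to $F/(F\circ\Theta)$. Hence the derivatives of $L_\delta\circ\Theta-L_\delta$ converge. The translations show that the coefficients of $A_iA_j$ and $\lambda_iA_j$ in $L_\delta$ converge, and the reflection shows that those of $A_j$ do.
\end{proof}

\subsection{Matching the spin structures}
Regard $Z_\ep$ as a function of $\lambda$, and let $L_{\delta,\ep}(\lambda)$ be the second order Taylor polynomial of $2\log Z_\ep$ at $\mathbf 1$. We have $F(\lambda,0)=\Delta_\ep(m^\lambda)=1+O(|\lambda-\mathbf 1|^3)$. So Lemma~\ref{lem:det} gives $L_\delta(\cdot,0)-L_{\delta,\ep}\to0$ modulo $2\pi i$, and
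\begin{equation}\label{eq:lim}
e^{-L_{\delta,\ep}}Z_\ep^2\to\Delta_\ep(m^\lambda),\qquad e^{-L_{\delta,\ep}}F_\delta\to\hat F ,
\end{equation}
where $\hat F$ is $F$ times the exponential of a quadratic polynomial. The first limit holds for every $\ep$.

Take $A=\pi k$ in the second limit. As $D+i\gamma(A)$ is skew-adjoint for real $A$, we have $\hat F(\mathbf 1,\pi k)\ne0$. Hence $L_{\delta,\ep+k}-L_{\delta,\ep}$ converges. The average of $L_{\delta,\ep}$ over $\ep$ is $2Q_\delta(a^\lambda)$, so $L_{\delta,\ep}-2Q_\delta$ tends to a quadratic polynomial $h_\ep$, and $\sum_\ep h_\ep=0$. The squares of the entire functions $e^{-Q_\delta}Z_\ep$ thus converge to $e^{h_\ep}\Delta_\ep$, and the functions themselves are positive at $\mathbf 1$. By Montel's theorem they converge to entire functions $\cP_\ep$ of $\lambda$ that satisfy (i) and are positive at $\mathbf 1$.

To check (ii), let $\lambda$ lie in a ball around the origin and let $t$ be large. For real $s$, the operator $D+is\gamma(k)+m^\lambda+t$ has an inverse $G_s$. So there is a continuous branch $f(s)=\log\hat F(\lambda+t\mathbf 1,sk)$. By~\eqref{eq:sym} it is even, and $f(s+2\pi)-f(s)$ is constant. Taking $s=-\pi$ shows that $f$ is periodic. For $|s|\le\pi$,
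\[
|f'''(s)|=2\,\big|\tr\big((\gamma(k)G_s)^3\big)\big|\le C\|(D+t)^{-1}\|_{S_3}^3\longrightarrow0\qquad\text{as }t\to\infty .
\]
Since $f''$ and $f'$ have mean zero, $f(\pi)-f(0)\to0$. This says that $(\cP_{\ep+k}/\cP_\ep)^2\to1$ at $\lambda+t\mathbf 1$, uniformly on the ball. The ratio itself is continuous in $\lambda$, and is positive at $\lambda=0$ by Lemma~\ref{lem:KW}. So it tends to $1$.

The conditions of the theorem determine the family on $\mathbb C^l$. Indeed, let $d_\ep$ be the difference of the polynomials $h_\ep$ of two such families. By (ii), the exponential of the polynomial $t\mapsto(d_\ep-d_{\ep'})(\lambda+t\mathbf 1)$ tends to $1$. Hence $d_\ep-d_{\ep'}$ is a constant in $2\pi i\mathbb Z$. As $\sum_\ep d_\ep=0$, each $d_\ep$ is an imaginary constant, and positivity at $\mathbf 1$ shows that the families agree.

In particular, the limits depend only on the masses $m^j$, and are compatible with linear changes of parameters. Every $m\in L^\infty$ is the mass of some sequence, for instance of $b_e$ times the average of $m$ over the ball of radius $\sqrt\delta$ around $p_e$. So the limits define a single family of functions on $L^\infty$. Together with~\eqref{eq:arf} this proves Theorem~\ref{thm:main}. \qed

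\section{Proofs of Theorems~\ref{thm:zeros}--\ref{thm:willmore}}

\subsection{Zeros in the critical window}
The functions $\tanh(\beta J_e)/y_e$ are holomorphic and uniformly bounded for $|\beta-1|\le\frac12$. So $\beta=1-\delta\lambda$ corresponds to $a_e=2\lambda J_e/\sinh2J_e+O(\delta)$, which has mass $\lambda\rho$. Theorem~\ref{thm:main} applies along every convergent sequence $\lambda_\delta$. Hence $Z_\delta(1-\delta\lambda)$, multiplied by a holomorphic function without zeros, converges locally uniformly to $\cZ(\lambda\rho)$. For positive weights $Z\ge|Z_\ep|$, and $D_\ep+\rho$ is injective. Therefore $\cZ(\rho)\ge|\cP_\ep(\rho)|>0$, and Hurwitz's theorem gives the first claim of Theorem~\ref{thm:zeros}.

Let $\gen=0$, so that $\cZ^2=\Delta$. The operator $\rho^{-1}D$ is real, and skew-adjoint for the weight $\rho$. So $\Delta(\lambda\rho)$ vanishes exactly at its eigenvalues, which are imaginary and symmetric about zero. At such a $\lambda$, the kernel of $D+\lambda\rho$ is also its cokernel, and the derivative in $\lambda$ induces on it the positive definite form $\int\rho|\psi|^2$. The order of the zero of $\Delta(\lambda\rho)$ is thus the dimension of the kernel, and that of $\cZ(\lambda\rho)$ is half of it.

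Finally, suppose that $(D+m)\phi=0$ with $\phi\ne0$. Then $\psi=e^{\sigma/2}\phi$ solves $D_0\psi=-\tilde m\psi$ with $\tilde m=e^\sigma m\in L^p(g_0)$. Since $p>2$, elliptic regularity gives $\psi\in L^\infty\cap H^1$. B\"ar~\cite{Bar} proved that every Dirac eigenvalue $i\mu$ of a smooth metric on the sphere satisfies $\mu^2\Area\ge4\pi$. For the metric $w^2g_0$, with all integrals taken in $g_0$, this gives
\[
\int w^2\cdot\int w^{-1}|D_0\psi|^2\ge4\pi\int w|\psi|^2 .
\]
By approximation this holds for $w=|\tilde m|+\eta$ with $\eta>0$. For this choice $w^{-1}|D_0\psi|^2\le w|\psi|^2$, so $\int w^2\ge4\pi$. Letting $\eta\to0$ gives $\int|m|^2dA_g\ge4\pi$. On the unit sphere $\pm i$ are Dirac eigenvalues, so the constant is attained. \qed

\subsection{Zeros on mesoscopic scales}
Let $\cC=\emptyset$. The matrix $(1+\lambda r)^{-1}\sK_1$ is conjugate to $\sK_z$ with $z_e=x_e(\lambda)/y_e$. By Lemma~\ref{lem:KW},
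\[
\det(\sD+\lambda)=\prod_u(r_u^{-1}+\lambda)^2\,Z_\ep(x(\lambda))^2 .
\]
So the zeros are eigenvalues of $-\sD$. For $|\lambda|=o(1/\delta)$ every eigenvalue is a zero, with half the multiplicity.

Let $t\ge1$, $\sR_t=(\sD+t)^{-1}\Pi$ and $R_t=(D+t)^{-1}$. For $\|f\|=1$, put $\xi=\sR_tf$ and $\phi=R_tf$. Then $\|\xi\|,\|\phi\|\le1/t$ and $\|\phi\|_{H^1}\le C$. In the absence of cones, $\hat{\mathcal J}(\xi)\le C\mathcal J(\xi)+C\delta^{3/2}$. By~\eqref{eq:I} and Lemmas~\ref{lem:omega} and~\ref{lem:cons},
\[
|\langle\sD\xi,\phi\rangle+\langle\xi,D\phi\rangle|\le C\delta^{1/2}\mathcal J(\xi)+C\delta .
\]
The expression on the left is $\langle f,\Pi\phi\rangle+\langle\xi,f\rangle-2t\langle\xi,\phi\rangle$. We have $\|\phi-\Pi\phi\|\le C\delta$, $\Re\langle f,\phi\rangle=t\|\phi\|^2$ and $\Re\langle\xi,f\rangle=\frac12\mathcal J(\xi)^2+t\|\xi\|^2$. Taking real parts we obtain
\begin{equation}\label{eq:rate}
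\mathcal J(\xi)^2+t\|\xi-\phi\|^2\le C\delta\|f\|^2 .
\end{equation}
If $\sD\xi=-\lambda\xi$, then $-\Re\lambda\,\|\xi\|^2=\frac12\mathcal J(\xi)^2$. So~\eqref{eq:rate} with $t=1$ and $f=(1-\lambda)\xi$ proves the first claim of Theorem~\ref{thm:weyl}.

By~\eqref{eq:I} and~\eqref{eq:rate}, the operator $I\sR_t$ is uniformly bounded from $L^2$ to $H^1$, and differs from $\sR_t$ by $O(\delta)$. As $\sR_t$ has rank $O(\delta^{-2})$, its $j$-th singular value is at most $C\min(t^{-1},j^{-1/2})$. The same is true of $R_t$. Since also $\|\sR_t-R_t\|\le C(\delta/t)^{1/2}$, we get
\[
\|\sR_t\|_{S_3}^3+\|R_t\|_{S_3}^3\le C/t,\qquad \|\sR_t-R_t\|_{S_3}^3\le C(\delta/t)^{1/2},
\]
and hence
\begin{equation}\label{eq:tr}
t\,|\tr\sR_t^3-\tr R_t^3|\le C(\delta t)^{1/6}.
\end{equation}
By Weyl's inequality between eigenvalues and singular values, applied to $\sR_1$, the operator $\sD$ has at most $C(1+\tau)^2$ eigenvalues of modulus at most $\tau$.

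Now let $t\to\infty$ with $\delta t\to0$, and let $\nu$ be a subsequential limit of $t^{-2}$ times the counting measure of the eigenvalues of $-\sD/t$. By the first claim $\nu$ is supported on the imaginary axis. It is symmetric because $\sD$ is real, and it gives mass at most $C\tau^2$ to the disc of radius $\tau$. By the classical Weyl law, the corresponding limit $\nu_0$ for $D$ gives this disc the mass $\Area(M)\tau^2/(2\pi)$.

Applying~\eqref{eq:tr} at $st$ shows that $\int(s-z)^{-3}\,d(\nu-\nu_0)(z)=0$ for all $s>0$. The passage to the limit is justified by the quadratic counting bound, as all eigenvalues lie in the closed left half-plane. By Stieltjes inversion, the second distributional derivative of $\nu-\nu_0$ along the axis vanishes, so this measure has an affine density. Symmetry makes the density constant, and the bound $C\tau^2$ as $\tau\to0$ makes it zero. Thus $\nu=\nu_0$, and halving the multiplicities proves Theorem~\ref{thm:weyl}. \qed

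\subsection{The exact Willmore inequality}
Orient the circumcircle of each face by the orientation of the sphere, and let $\beta_e\in[0,\pi]$ be the angle between the two oriented circles through the endpoints of $e$. Inversion at a vertex $v$ sends the neighbours of $v$ to the corners of a closed polygon in $\mathbb R^3$ with exterior angles $\beta_e$. By Fenchel's inequality, $\sum_{e\ni v}\beta_e\ge2\pi$. This is Bobenko's inequality~\cite{Bob}. Summing over $v$ and using Euler's formula,
\begin{equation}\label{eq:bob}
\sum_e(\beta_e+\varphi_{ue}+\varphi_{u'e}-\pi)\ge\pi(|V|+|U|-|E|)=2\pi .
\end{equation}
It suffices to bound each summand by $W(x_e)$.

Fix $e$ and write $\varphi,\varphi',\vartheta,\beta,x,y$ for its data. By continuity we may assume $0<|\vartheta|<\pi$. The tangent-chord theorem gives
\[
\cos\beta=-\cos\varphi\cos\varphi'+\sin\varphi\sin\varphi'\cos\vartheta .
\]
So $c=\pi-\beta$ is the third side of the spherical triangle in which the sides $\varphi,\varphi'$ enclose the angle $\pi-|\vartheta|$. The summand equals $\varphi+\varphi'-c$. Let $\alpha,\alpha'$ be the angles of this triangle opposite to $\varphi,\varphi'$.

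Keeping $\vartheta$ and $y$ fixed, vary the triangle by setting $\tan(\varphi/2)=ye^s$ and $\tan(\varphi'/2)=ye^{-s}$. Then
\[
\frac d{ds}(\varphi+\varphi'-c)=\sin\varphi\,(1-\cos\alpha')-\sin\varphi'\,(1-\cos\alpha).
\]
By the law of sines this is a positive multiple of $\tan(\alpha'/2)-\tan(\alpha/2)$, which has the sign of $\varphi'-\varphi$. The summand is therefore largest at $s=0$.

At $s=0$ we have $\varphi+\varphi'=4\arctan|x|$. The points $x$ and $1/x$ of the Riemann sphere have colatitudes $\varphi$ and $\pi-\varphi$, and their longitudes differ by $\vartheta$. Hence
\[
\beta=\mathrm d(x,1/x)\le2\,\mathrm d(x,1)=4\arctan|x^*| .
\]
So the summand is at most $W(x)$, and~\eqref{eq:bob} proves the inequality. For the regular tetrahedron, $x=(1\pm i\sqrt2)/3$ and $|x|=|x^*|=1/\sqrt3$, so $W=\pi/3$ on each of the six edges. \qed

\end{document}
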